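\documentclass[a4paper,12pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{a4wide}

\newenvironment{proof}{\noindent\textbf{Proof:}}{\hspace{\stretch{1}}$\Box$\medskip}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\p}{\partial}
\newcommand{\curl}{\nabla\wedge}
\newcommand{\Hc}{H({\rm curl})}
\newcommand{\Hco}{H_0({\rm curl})}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Gin}{\Gamma_{\rm in}}
\newcommand{\Gout}{\Gamma_{\rm out}}

\begin{document}
\title{Inverse boundary value problem for Maxwell equations with partial data and a bounded measurable anisotropic conductivity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We show that partial boundary data for the Maxwell system, on any band of frequencies, determine a conductivity which is an arbitrary bounded measurable nonnegative symmetric matrix. There is no ambiguity by changes of variables. The permittivity and permeability are constant. Local data determine the conductivity outside the convex hull of the inaccessible boundary. It is determined everywhere by front and back face data in a convex domain, and by data on any open patch if it is known near the boundary. The results extend to dispersive media. The main tool is a support theorem for a non-abelian ray transform with bounded measurable coefficients.
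\end{abstract}

\section*{Introduction.}

Let $\Omega\subset\R^3$ be a bounded connected open set with Lipschitz boundary and exterior unit normal $\nu$. We take the permittivity and the permeability to be constant, and choose units in which both equal one. The conductivity is only required to satisfy
\begin{equation}\label{sigma}
\sigma\in L^\infty(\Omega;\R^{3\times3}),\qquad \sigma=\sigma^t\geq0.
\end{equation}
At the frequency $\omega>0$ the electric and magnetic fields solve
\begin{equation}\label{maxwell}
\left\{\begin{array}{l}
\curl H+i\omega E=\sigma E,\\
\curl E-i\omega H=0
\end{array}\right.\quad\text{in }\Omega,\qquad\qquad \nu\wedge H=a\quad\text{on }\p\Omega.
\end{equation}
Except for a discrete set of resonant frequencies this problem is well posed, and it defines the {\em impedance map}
\[
\Lambda_\sigma(\omega):\ a\mapsto\nu\wedge E|_{\p\Omega}.
\]
We ask whether $\sigma$ is determined when this map is known on a part of the boundary and for $\omega$ in a small interval.

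The static version of this question is Calder\'on's problem \cite{C}. In the class \eqref{sigma} it has a negative answer even with full data, for two separate reasons. Anisotropic conductivities related by a diffeomorphism fixing the boundary have the same data, and by \cite{O2} there are distinct bounded, uniformly positive scalar conductivities with the same data. We will see that a band of frequencies removes both obstructions, also for partial data.

To state the results, let $\Hc$ be the space of $F\in L^2(\Omega)^3$ with $\curl F\in L^2(\Omega)^3$, let $\Hco$ be the subspace where $\nu\wedge F=0$, and put
\[
\langle E,H\rangle=\int_\Omega(\curl E\cdot H-E\cdot\curl H)\,dx=\int_{\p\Omega}(\nu\wedge E)\cdot H\,dS.
\]
The dot product is always bilinear. Let $\Gamma\subset\p\Omega$ be open. We say that $a$ is supported in $\Gamma$ if $a=\nu\wedge H$ for some $H\in\Hc$ vanishing near $\p\Omega\setminus\Gamma$, and that $\nu\wedge E|_\Gamma=0$ if $\langle E,H\rangle=0$ for all such $H$. Given open sets $\Gin,\Gout\subset\p\Omega$, we say that $\sigma_1$ and $\sigma_2$ have {\em the same data on $(\Gin,\Gout)$} if
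\begin{equation}\label{data}
\Lambda_{\sigma_1}(\omega)a|_{\Gout}=\Lambda_{\sigma_2}(\omega)a|_{\Gout}\quad\text{for all $a$ supported in $\Gin$},
\end{equation}
for all $\omega$ in some set of non-resonant frequencies with an accumulation point in $(0,\infty)$. The first result concerns local data.
\medskip

{\sc Theorem 1.} {\it Let $\Gamma\subset\p\Omega$ be open and let $\Gamma_0=\p\Omega\setminus\Gamma$. If $\sigma_1$ and $\sigma_2$ satisfy \eqref{sigma} and have the same data on $(\Gamma,\Gamma)$, then
\[
\sigma_1=\sigma_2\quad\text{almost everywhere in }\Omega\setminus\conv(\Gamma_0).
\]}

Here $\conv$ denotes the convex hull. In particular the conductivity is determined in all of $\Omega$ when $\Omega\subset\{x_3<0\}$ and $\Gamma_0\subset\{x_3=0\}$, which is the planar geometry of Caro, Ola and Salo \cite{COS}. The same is true whenever $\Gamma_0$ lies on the surface of a convex body disjoint from $\Omega$. Nothing is assumed about the conductivities near the boundary.

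In the second result the sources and the receivers occupy different sets. If $\Omega$ is convex and $x_0\notin\overline\Omega$, the front face $F(x_0)$ is the set of $x\in\p\Omega$ such that $(x-x_0)\cdot n\leq0$ for the exterior unit normal $n$ of some supporting plane at $x$. The back face $B(x_0)$ is defined by the opposite inequality.
\medskip

{\sc Theorem 2.} {\it Let $\Omega$ be convex, let $x_0\notin\overline\Omega$, and let $\Gin$ and $\Gout$ be open neighborhoods of $F(x_0)$ and $B(x_0)$ in $\p\Omega$. If $\sigma_1$ and $\sigma_2$ satisfy \eqref{sigma} and have the same data on $(\Gin,\Gout)$, then $\sigma_1=\sigma_2$ almost everywhere in $\Omega$.}
\medskip

If $\Omega$ is strictly convex, $\Gin$ can be any nonempty open set. Both sets may be small if the conductivity is known near the boundary. It need not have any regularity there.
\medskip

{\sc Theorem 3.} {\it Let $\Gamma\subset\p\Omega$ be open and nonempty. Let $\sigma_1$ and $\sigma_2$ satisfy \eqref{sigma} and coincide in a connected open set $U\subset\Omega$ such that $\Omega\setminus U$ is compact. If they have the same data on $(\Gamma,\Gamma)$, then $\sigma_1=\sigma_2$ almost everywhere in $\Omega$.}
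\medskip

We prove all three theorems for a wider class of frequency dependent conductivities, defined in Section 1. This class allows Debye, Drude and Lorentz dispersion with bounded measurable anisotropic parameters, and the whole dispersion law is recovered.

At a fixed frequency, uniqueness for isotropic Maxwell equations with full data is due to Ola, P\"aiv\"arinta and Somersalo \cite{OPS}. The regularity was lowered to $C^1$ in \cite{CZ} and to Lipschitz in \cite{P}. Partial data results for regular isotropic coefficients were obtained by reflection in \cite{COS}, following \cite{I}, by Carleman estimates in \cite{COST}, following \cite{KSU}, and for coefficients known near the boundary in \cite{BMR}, following \cite{AU}. The geometries in Theorems 2 and 3 come from \cite{KSU} and \cite{AU}, and determination outside a convex hull appears for the Schr\"odinger equation in \cite{KS}. Smooth anisotropic media whose permittivity and permeability are proportional are treated in \cite{KLS} in the time domain, and in \cite{KSaU} at a fixed frequency.

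For scalar equations there has been great recent progress. The smooth anisotropic Calder\'on problem with data on an arbitrary patch was solved in \cite{O1}; see \cite{CFKU} for extensions and \cite{FK} for another proof in the isotropic case. These works, like the partial data results above, use Carleman estimates or unique continuation at a fixed frequency. In \eqref{maxwell} the matrix $\gamma=I+i\sigma/\omega$ is a principal coefficient, since $\nabla\cdot(\gamma E)=0$, and unique continuation can fail for elliptic equations as soon as such a coefficient is not Lipschitz \cite{Pl}. We know of no earlier partial data theorem for Maxwell equations which determines a general bounded measurable conductivity.

The price is that we use infinitely many frequencies and a constant permittivity and permeability. We do not settle the anisotropic problem at a single frequency. Nor do we determine $\sigma$ inside $\conv(\Gamma_0)$ from local data alone, so the spherical geometry of \cite{COS} is covered only in part.

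The proof starts by continuing the data to large imaginary frequencies. There an energy estimate gives solutions concentrated in thin tubes, and these lead to the ray transform of polarization tomography \cite{S,NS}. This transform carries matrix weights which depend on the unknown conductivities and are merely measurable. The main difficulty is to prove a support theorem for it. The local theorems of \cite{UV,PSUZ} are microlocal and need smooth weights, and in the plane injectivity can fail even for a smooth positive weight \cite{B}. We use only that the coefficients of the transport equation are polynomial in the direction. In each plane which cuts a small cap from the support, we extend the solution of this equation holomorphically to complex directions, a device which comes from \cite{ABK,N,E}. We then insert an exponential weight, as in \cite{UV}. In planes tilted against the weight, Cauchy's formula gains a full power of the large parameter without differentiating any coefficient, and finitely many tilts control the whole Fourier transform. For Theorem 3 we also prove an asymptotic substitute for unique continuation.

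Section 1 contains the continuation in frequency and the energy estimate. The special solutions are built in Section 2, and Section 3 gives the integral identity and introduces the ray transform. The support theorem is proved in Section 4. The last three sections prove Theorems 1, 2 and 3.

\section{Imaginary frequencies and a weighted estimate.}

Put $z=-i\omega$. For $u=(E,H)$ the equations in \eqref{maxwell} read $L_zu=0$, where
\[
L_zu=\big((z+\sigma)E-\curl H,\ zH+\curl E\big).
\]
Let $\mathcal S$ be the space of complex symmetric $3\times3$ matrices. Fix a connected open set $\mathcal O\subset\C\setminus\{0\}$ which contains all large positive numbers. We call a holomorphic map $\sigma:\mathcal O\to L^\infty(\Omega;\mathcal S)$ {\em admissible} if
\begin{itemize}
\item[(i)] for each $z\in\mathcal O$ there is $c\in\C$ such that $\re\big(c(z+\sigma(z))v\cdot\overline v\big)\geq|v|^2$ almost everywhere, for all $v\in\C^3$;
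\item[(ii)] for large $\tau>0$ one has $\sigma(\tau)=\sum_{m\geq0}\tau^{-m}\sigma^{(m)}$, with convergence in $L^\infty$.
\end{itemize}
A conductivity satisfying \eqref{sigma} is admissible with $\mathcal O=\C\setminus(-\infty,0]$: in (i) take a large positive multiple of $e^{-i(\arg z)/2}$. From now on $\sigma$, $\sigma_1$ and $\sigma_2$ are admissible, and are extended by zero outside $\Omega$. Having the same data means that \eqref{data} holds on a set of non-resonant $z$ which accumulates in $\mathcal O$. To prove that $\sigma_1=\sigma_2$ on some set, it is enough to show that $\sigma_1^{(m)}=\sigma_2^{(m)}$ there for every $m$.

Unmarked norms are $L^2$ norms, and the constants $C,c>0$ do not depend on $\tau$.

\begin{lemma}\label{agmon}
For large $\tau>0$ the operator $L_\tau:\Hc\times\Hco\to L^2(\Omega)^6$ has an inverse $R_\tau$. For every real function $\psi$ on $\R^3$ with Lipschitz constant at most one,
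\begin{equation}\label{agmon1}
\|e^{\tau\psi}R_\tau F\|\leq C\|e^{\tau\psi}F\|.
\end{equation}
Let $\theta\in\R^3$ be a unit vector and let $Z,K\subset\R^3$ be compact, with $K$ disjoint from $Z+[0,\infty)\theta$. Then for $F$ supported in $Z$,
\begin{equation}\label{agmon2}
\|e^{\tau\theta\cdot x}R_\tau F\|_{L^2(\Omega\cap K)}\leq Ce^{-c\tau}\|e^{\tau\theta\cdot x}F\|.
\end{equation}
\end{lemma}

\begin{proof}
Eliminating $E$ from $L_zu=F$ leads to the form
\[
b_z(H,H')=\int_\Omega(z+\sigma)^{-1}\curl H\cdot\curl\overline{H'}+zH\cdot\overline{H'}\,dx
\]
on $\Hco$. It is coercive for large $z=\tau$, so $R_\tau$ exists.

Choose $\tau_0$ with $\|\sigma(\tau)\|_{L^\infty}\leq\tau_0-1$ for all $\tau\geq\tau_0$, and put $w=e^{(\tau-\tau_0)\psi}$. If $H\in\Hco$, integration by parts gives
\[
\re\int_\Omega w^2L_\tau u\cdot\overline u\,dx=\tau\|wu\|^2+\re\int_\Omega w^2\sigma E\cdot\overline E-\nabla(w^2)\cdot(E\wedge\overline H)\,dx.
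\]
Since $|\nabla(w^2)|\,|E|\,|H|\leq(\tau-\tau_0)w^2|u|^2$, the right side is at least $\|wu\|^2$. Hence $\|wu\|\leq\|wL_\tau u\|$. This gives \eqref{agmon1}, because the oscillation of $\tau_0\psi$ on $\Omega$ is at most $\tau_0\operatorname{diam}\Omega$.

For \eqref{agmon2} take $\psi(x)=\min_{y\in Z}(\theta\cdot y+|x-y|)$. Then $\psi(x)\geq\theta\cdot x$, with equality exactly on $Z+[0,\infty)\theta$. Thus $\psi=\theta\cdot x$ on $Z$ and $\psi\geq\theta\cdot x+c$ on $K$.
\end{proof}

\begin{lemma}\label{continuation}
The problem \eqref{maxwell} is well posed for $z$ outside a discrete subset of $\mathcal O$, and the impedance map is meromorphic in $z$. If $\sigma_1$ and $\sigma_2$ have the same data on $(\Gin,\Gout)$, then \eqref{data} holds for $\omega=i\tau$ and all large $\tau$.
\end{lemma}

\begin{proof}
Write $\Hco=N\oplus X$, where $N$ is the kernel of the curl and $X$ its orthogonal complement. The form $b_z$ is block diagonal in this decomposition, and on $N$ it is $z$ times the inner product. The fields in $X$ are divergence free, so $X$ embeds compactly in $L^2$ by Weber's theorem \cite{W}. By (i), a nonzero multiple of $b_z$ is coercive on $X$ up to a compact form. So $b_z$ is a holomorphic Fredholm family on $\mathcal O$, invertible for large $\tau$. The analytic Fredholm theorem gives the first two claims. The last one follows from the identity theorem for meromorphic functions.
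\end{proof}

\section{Construction of solutions concentrated in tubes.}

For $\theta\in\C^3$ with $\theta\cdot\theta=1$ we write $\p_\theta=\theta\cdot\nabla$ and $\Pi_\theta=I-\theta\theta^t$. In this section $\theta$ is real. An {\em amplitude} for $\theta$ is a compactly supported $A\in L^2(\R^3)^3$ with $\theta\cdot A=0$ and $\p_\theta A\in L^2$. We put
\[
TA=2\p_\theta A+\Pi_\theta\sigma^{(0)}A.
\]
Let $g^\sharp$ denote the convolution of $g$ with a standard mollifier supported in the ball of radius $\tau^{-1/3}$. Define $\tilde u=(\tilde E,\tilde H)$ by
\begin{equation}\label{quasi}
\tilde E=e^{-\tau\theta\cdot x}(A^\sharp+\tau^{-1}\alpha\theta),\qquad
\tilde H=e^{-\tau\theta\cdot x}(\theta\wedge A^\sharp-\tau^{-1}\curl A^\sharp),
\end{equation}
where $\alpha=\nabla\cdot A^\sharp-(\theta\cdot\sigma^{(0)}A)^\sharp$.

\begin{prop}\label{beam}
Let $A$ be an amplitude for $\theta$, and let $u_A=(E_A,H_A)$ be the solution of
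\[
L_\tau u_A=(e^{-\tau\theta\cdot x}TA,0)\ \text{ in }\Omega,\qquad\nu\wedge H_A=\nu\wedge\tilde H\ \text{ on }\p\Omega.
\]
Then $e^{\tau\theta\cdot x}E_A\to A$ in $L^2(\Omega)$ as $\tau\to\infty$. If $K$ is compact and disjoint from $\supp A+\R\theta$, then $\|e^{\tau\theta\cdot x}E_A\|_{L^2(\Omega\cap K)}\leq Ce^{-c\tau}$.
\end{prop}

\begin{proof}
Since $\theta\cdot A^\sharp=0$, we have
\[
\theta\wedge(\theta\wedge A^\sharp)=-A^\sharp,\qquad\theta\wedge(\curl A^\sharp)=-\p_\theta A^\sharp,\qquad\curl(\theta\wedge A^\sharp)=(\nabla\cdot A^\sharp)\theta-\p_\theta A^\sharp.
\]
Therefore
\[
e^{\tau\theta\cdot x}L_\tau\tilde u=\big(2\p_\theta A^\sharp+\sigma A^\sharp-(\theta\cdot\sigma^{(0)}A)^\sharp\theta,\ 0\big)
+\tau^{-1}\big(\alpha\sigma\theta+\curl\curl A^\sharp,\ \nabla\alpha\wedge\theta\big).
\]
The first term tends to $(TA,0)$ in $L^2$. The second contains at most two derivatives of mollified $L^2$ functions, so its norm is $O(\tau^{-1/3})$. Thus $F=L_\tau\tilde u-(e^{-\tau\theta\cdot x}TA,0)$ satisfies $\|e^{\tau\theta\cdot x}F\|\to0$. Now $u_A=\tilde u-R_\tau F$ and $e^{\tau\theta\cdot x}\tilde E\to A$. The two claims follow from \eqref{agmon1} with $\psi=\theta\cdot x$, and from \eqref{agmon2} with $Z$ a small closed neighborhood of $\supp A$.
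\end{proof}

If $\supp A\cap\p\Omega$ is contained in an open set $\Gamma\subset\p\Omega$, then $\nu\wedge H_A$ is supported in $\Gamma$ for large $\tau$.

\section{The orthogonality identity and the ray transform.}

Suppose that $(E,H)$ and $(E',H')$ in $\Hc^2$ solve $L_\tau u=(J,0)$ and $L'_\tau u'=(J',0)$, with conductivities $\sigma$ and $\sigma'$. Inserting the equations in the definition of the pairing and using the symmetry of the conductivities, we get
\begin{equation}\label{green}
\langle E,H'\rangle-\langle E',H\rangle=\int_\Omega(\sigma-\sigma')E\cdot E'+E\cdot J'-E'\cdot J\,dx.
\end{equation}

\begin{prop}\label{orth}
Assume that $\sigma_1$ and $\sigma_2$ have the same data on $(\Gin,\Gout)$, and let $\tau$ be large. Let $(E_j,H_j)$ solve $L_\tau u=0$ with conductivity $\sigma_j$, with $\nu\wedge H_1$ supported in $\Gin$ and $\nu\wedge H_2$ supported in $\Gout$. Then
\[
\int_\Omega(\sigma_1-\sigma_2)E_1\cdot E_2\,dx=0.
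\]
\end{prop}

\begin{proof}
Let $(E,H)$ be the solution for $\sigma_2$ with $\nu\wedge H=\nu\wedge H_1$. By \eqref{green}, $\langle E,H_2\rangle=\langle E_2,H\rangle=\langle E_2,H_1\rangle$. Using \eqref{green} again, the integral equals $\langle E_1-E,H_2\rangle$, which vanishes by Lemma \ref{continuation}.
\end{proof}

We next describe the transform which arises from this identity as $\tau\to\infty$. Put
\[
M_j(x,\theta)=\tfrac12\Pi_\theta\sigma_j^{(0)}(x)\Pi_\theta,\qquad j=1,2.
\]
For real $\theta$ write $x=y+s\theta$ with $y\perp\theta$. On almost every line of direction $\theta$, let $P_j$ be the $3\times3$ matrix solving $\p_\theta P_j+M_jP_j=0$ with $P_j=I$ for $s$ near $-\infty$. Both $P_j$ and $P_j^{-1}$ are bounded measurable functions of $x$. For compactly supported $f\in L^\infty(\R^3;\mathcal S)$ and an oriented line $\ell$ of direction $\theta$, define
\[
\mathcal If(\ell)=\int_\ell P_2^{-1}\Pi_\theta f\Pi_\theta P_1\,ds.
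\]
We say that $\mathcal If$ {\em vanishes near} $\ell_0$ if $\ell_0$ has a neighborhood in which, for every $\theta$, almost every line of direction $\theta$ satisfies $\mathcal If(\ell)=0$.

A {\em tube} is a set $D+\R\theta$, where $D\subset\theta^\perp$ is a closed disc. A {\em test pair} for this tube is a pair
\[
A=\varphi(y)\chi(s)\,\Pi_\theta P_1v,\qquad B=1_D(y)\chi(s)\,\Pi_\theta(P_2^{-1})^tv',
\]
where $v,v'\in\C^3$, $\varphi$ is bounded, measurable and zero outside $D$, and $\chi\in C_0^\infty(\R)$ satisfies $\chi(\theta\cdot x)=1$ near $\overline\Omega$. Near $\overline\Omega$ we have
\begin{equation}\label{transport}
2\p_\theta A+\Pi_\theta\sigma_1^{(0)}A=0,\qquad-2\p_\theta B+\Pi_\theta\sigma_2^{(0)}B=0.
\end{equation}
We will always apply Proposition \ref{beam} to $A$ with $(\theta,\sigma_1)$ and to $B$ with $(-\theta,\sigma_2)$. If $f=0$ outside $\Omega$, then
\[
\int fA\cdot B\,dx=\int_D\varphi(y)\,v'\cdot\mathcal If(y+\R\theta)v\,dy.
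\]
Hence, for such $f$,
\begin{equation}\label{tubecrit}
\int fA\cdot B\,dx=0\ \text{ for all test pairs}\quad\Longrightarrow\quad\mathcal If=0\ \text{ on almost every line of the tube}.
\end{equation}

\section{A support theorem with bounded coefficients.}

The next proposition is the main step of the paper. In it $\sigma_1^{(0)}$ and $\sigma_2^{(0)}$ may be any compactly supported elements of $L^\infty(\R^3;\mathcal S)$.

\begin{prop}\label{support}
Let $f\in L^\infty(\R^3;\mathcal S)$ be supported in a closed ball, and let $\ell_0$ be an oriented line tangent to this ball at a point $p$. If $\mathcal If$ vanishes near $\ell_0$, then $f=0$ near $p$.
\end{prop}

We first fix the geometry. Choose coordinates so that $p=0$, the direction of $\ell_0$ is $e_1$, and
\begin{equation}\label{parab}
\supp f\subset\{x_3\leq-c_0|x|^2\},\qquad c_0>0.
\end{equation}
For small $\epsilon>0$ let $\mathcal N$ be the set of unit vectors $n\in\R^3$ with $0<|n-e_3|<\epsilon$. For $n\in\mathcal N$ put
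\[
f_n=1_{\{n\cdot x>-\epsilon^2\}}f.
\]
On $\supp f_n$ we have $c_0|x|^2\leq\epsilon^2+\epsilon|x|$. So $f_n$ is supported in the closed ball $\mathcal B=\{|x|\leq r\}$, where $r=C\epsilon$. On $\supp(f-f_n)$ we have $|x|\geq\epsilon^2$, so
\begin{equation}\label{deep}
\supp(f-f_n)\subset\{x_3\leq-c_0\epsilon^4\}.
\end{equation}

Given $n$, take an orthonormal basis $v_1,v_2$ of $n^\perp$. The complex vectors $\theta$ with $\theta\cdot n=0$ and $\theta\cdot\theta=1$ are parametrized by
\[
\theta(w)=\frac{w+w^{-1}}2\,v_1+\frac{w-w^{-1}}{2i}\,v_2,\qquad w\in\C\setminus\{0\}.
\]
For $w=e^{t+i\phi}$ this is
\begin{equation}\label{polar}
\theta(w)=(\cosh t)\,b-i(\sinh t)\,b',
\end{equation}
where $b=v_1\cos\phi+v_2\sin\phi$ and $b'=-v_1\sin\phi+v_2\cos\phi$. The real directions correspond to $|w|=1$. We work in the annulus $\mathcal A=\{1/5<|w|<5\}$. For $3\times3$ matrix functions $Q$ put
\[
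M(w)Q=M_2(\cdot,\theta(w))Q-QM_1(\cdot,\theta(w)),\qquad F(w)=\Pi_{\theta(w)}f_n\Pi_{\theta(w)}.
\]
These are holomorphic in $w$, and bounded uniformly in $w\in\mathcal A$, $n$ and $\epsilon$.

We now fix $\epsilon$ so small that two things hold. First, the operator norm of $M(w)$ on $L^2$ satisfies
\begin{equation}\label{small}
2r\|M(w)\|\leq\tfrac12,\qquad w\in\mathcal A.
\end{equation}
Second, for each $n\in\mathcal N$ there is an open arc of real directions $\theta\perp n$ such that $\mathcal If=0$ on almost every line of direction $\theta$ which meets $\mathcal B$. This is possible because lines meeting $\mathcal B$ with direction close to $e_1$ are close to $\ell_0$. On a line orthogonal to $n$ the function $f_n$ equals either $f$ or $0$. Hence, for $\theta$ in the arc,
\begin{equation}\label{arc}
\mathcal If_n=0\quad\text{on almost every line of direction $\theta$}.
\end{equation}

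\begin{lemma}\label{holom}
Let $n\in\mathcal N$. There is a holomorphic map $Q:\mathcal A\to L^2(\R^3;\C^{3\times3})$ such that
\begin{equation}\label{eqQ}
\p_{\theta(w)}Q(w)+M(w)Q(w)=F(w)\ \text{ in }\R^3,\qquad\supp Q(w)\subset\mathcal B.
\end{equation}
The function $g(w)=\p_{\theta(w)}Q(w)$ satisfies $\|e^{\lambda x_3}g(w)\|\leq C\|e^{\lambda x_3}f\|$ for all $w\in\mathcal A$ and $\lambda\geq0$.
\end{lemma}

\begin{proof}
{\em An a priori estimate.} With the notation of \eqref{polar}, let $s=b\cdot x$ and take the partial Fourier transform in the variable $b'\cdot x$, with dual variable $\eta$. Then $\p_{\theta(w)}$ becomes
\begin{equation}\label{ode}
(\cosh t)\,\p_s+\eta\sinh t.
\end{equation}
For any $\kappa\in\C$, the operator $(\cosh t)\p_s+\kappa$ has a fundamental solution of modulus at most one, supported in $s\geq0$ if $\re\kappa\geq0$ and in $s\leq0$ otherwise. Conjugation by $e^{\lambda x_3}$ only adds a constant to \eqref{ode}. Therefore
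\[
\|e^{\lambda x_3}Q\|\leq2r\|e^{\lambda x_3}\p_{\theta(w)}Q\|
\]
if $Q$ is supported in $\mathcal B$ and $Q,\p_{\theta(w)}Q\in L^2$. By \eqref{small}, for each $w$ the problem \eqref{eqQ} has at most one solution in $L^2$, and any solution satisfies $\|e^{\lambda x_3}g(w)\|\leq2\|e^{\lambda x_3}F(w)\|$. It remains to construct a holomorphic solution.

{\em Solutions for non-real directions.} For $|w|\neq1$ let $G_w$ be the Fourier multiplier with symbol $(i\theta(w)\cdot k)^{-1}$. After the partial Fourier transform it is convolution in $s$ with the above fundamental solution of \eqref{ode}. So $G_w$ maps $L^2(\mathcal B)$ to $L^2(\{|x|\leq\rho\})$ with norm at most $2(r\rho)^{1/2}$, and $\p_{\theta(w)}G_w=I$. We have $|\theta(w)\cdot k|\geq|\sinh t|\,|n\wedge k|$, and $|n\wedge k|^{-1}$ is locally integrable in $\R^3$. Thus the matrix elements of $G_w$ between test functions are holomorphic in $w$ for $|w|\neq1$, and by the uniform bound $G_w$ is holomorphic as an operator.

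Fix $\phi$ and let $t\to0\pm$. By dominated convergence, $G_w$ converges strongly to an operator $G_\phi^\pm$. For each $\eta\neq0$ this operator is integration in $s$ from $-\infty$ or from $+\infty$, according to the sign of $\pm\eta$. In particular
\begin{equation}\label{leftinv}
G_\phi^\pm\p_bQ=Q\qquad\text{if }\supp Q\subset\mathcal B\text{ and }Q,\p_bQ\in L^2.
\end{equation}
By \eqref{small} we may define, for $w\in\mathcal A$ with $|w|\neq1$,
\[
g(w)=(I+1_{\mathcal B}M(w)G_w)^{-1}F(w)\in L^2(\mathcal B),\qquad Q(w)=G_wg(w).
\]
On each half of the annulus, $Q$ is bounded and holomorphic with values in $L^2$ of any ball. It satisfies
\begin{equation}\label{eqQ2}
\p_{\theta(w)}Q(w)+1_{\mathcal B}M(w)Q(w)=F(w).
\end{equation}
The Neumann series shows that $Q$ has radial limits $Q^\pm(\phi)$ for every $\phi$, given by the same formulas with $G_\phi^\pm$ in place of $G_w$.

{\em The support.} Let $\theta=\theta(e^{i\phi})$ belong to the arc in \eqref{arc}, and define along lines of direction $\theta$
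\[
Q_0=P_2\Big(\int_{-\infty}^sP_2^{-1}\Pi_\theta f_n\Pi_\theta P_1\,ds'\Big)P_1^{-1}.
\]
This bounded function solves the equation in \eqref{eqQ}. It is supported in $\mathcal B$, by \eqref{arc} and the convexity of $\mathcal B$. By \eqref{leftinv}, $g_0=\p_\theta Q_0$ satisfies $(I+1_{\mathcal B}M(e^{i\phi})G_\phi^\pm)g_0=F(e^{i\phi})$. Hence $Q^\pm(\phi)=G_\phi^\pm g_0=Q_0$.

Let $\zeta\in C_0^\infty(\R^3\setminus\mathcal B)$. On each half of the annulus, $\int\zeta Q(w)\,dx$ is a bounded holomorphic function whose radial limits vanish on an arc of the unit circle. It is therefore zero. So $Q(w)$ is supported in $\mathcal B$, and \eqref{eqQ2} becomes \eqref{eqQ}.

Passing to the limit, both $Q^+(\phi)$ and $Q^-(\phi)$ solve \eqref{eqQ} at $w=e^{i\phi}$, now for every $\phi$. By uniqueness they are equal. Since $Q$ is bounded, Cauchy's formula and dominated convergence show that it extends holomorphically across the unit circle.
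\end{proof}

We use the Fourier--Laplace transform $\hat h(\xi)=\int e^{-i\xi\cdot x}h(x)\,dx$ at the points
\[
\xi=k+i\lambda e_3,\qquad k\in\R^3.
\]
Its $L^2$ norm in $k$ is a fixed multiple of $\|e^{\lambda x_3}h\|$. For $n\in\mathcal N$ let
\[
\Theta_n(\xi)=\{\theta(w):\ 2/3<|w|<3/2,\ \theta(w)\cdot\xi=0\}.
\]
By \eqref{polar}, the condition on $|w|$ says that $|\operatorname{Im}\theta(w)|<5/12$.

\begin{lemma}\label{gain}
Let $n\in\mathcal N$ and $\lambda>0$. There is a function $\beta_n\geq0$ on $\R^3$ such that
\[
|\Pi_\theta\hat f_n(\xi)\Pi_\theta|\leq\beta_n(k)\qquad\text{for all $\xi=k+i\lambda e_3$ and $\theta\in\Theta_n(\xi)$},
\]
and $\|\beta_n\|\leq C_n\lambda^{-1}\|e^{\lambda x_3}f\|$, with $C_n$ independent of $\lambda$.
\end{lemma}

\begin{proof}
For fixed $\xi$ the functions $\hat Q(\xi,w)$ and $\hat g(\xi,w)$ are holomorphic in $\mathcal A$, and
\[
i(\theta(w)\cdot\xi)\,\hat Q(\xi,w)=\hat g(\xi,w).
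\]
Here $\theta(w)\cdot\xi=\alpha_1w+\alpha_2w^{-1}$, with
\[
2|\alpha_1|^2+2|\alpha_2|^2=|\xi\cdot v_1|^2+|\xi\cdot v_2|^2\geq\lambda^2|n\wedge e_3|^2.
\]
Note that $n\wedge e_3\neq0$. On the circle $|w|=\rho$ we have $|\theta(w)\cdot\xi|\geq\big|\rho|\alpha_1|-\rho^{-1}|\alpha_2|\big|$. For two different radii these linear forms in $(|\alpha_1|,|\alpha_2|)$ are independent. Consequently $|\theta(w)\cdot\xi|\geq c_n\lambda$ on at least one of the circles of radii $3$ and $4$, and on at least one of the circles of radii $1/3$ and $1/4$. Let $\Sigma$ be the union of the four circles. Cauchy's formula on the two good ones gives
\[
|\hat Q(\xi,w)|^2\leq C_n\lambda^{-2}\int_\Sigma|\hat g(\xi,w')|^2\,|dw'|,\qquad1/2\leq|w|\leq2.
\]
Integrating in $k$ and using Lemma \ref{holom}, we obtain
\begin{equation}\label{Qgain}
\|e^{\lambda x_3}Q(w)\|\leq C_n\lambda^{-1}\|e^{\lambda x_3}f\|,\qquad1/2\leq|w|\leq2.
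\end{equation}
The function $h(w)=M(w)Q(w)$ is holomorphic and also satisfies \eqref{Qgain}. Put
\[
\beta_n(k)=\sup_{2/3<|w|<3/2}|\hat h(\xi,w)|.
\]
Cauchy's formula on the circles of radii $1/2$ and $2$ gives the required bound for $\|\beta_n\|$. Finally, if $\theta(w)\cdot\xi=0$, the transform of \eqref{eqQ} reads $\Pi_{\theta(w)}\hat f_n(\xi)\Pi_{\theta(w)}=\hat h(\xi,w)$.
\end{proof}

The last lemma shows that finitely many families of planes are enough.

\begin{lemma}\label{algebra}
There are $n_1,\dots,n_J\in\mathcal N$ and $C>0$ with the following property. For every $\xi=k+i\lambda e_3\neq0$ with $\lambda\geq0$ one can find $\theta_1,\theta_2,\theta_3\in\bigcup_j\Theta_{n_j}(\xi)$ such that
\begin{equation}\label{three}
|Y|\leq C\sum_{l=1}^3|\Pi_{\theta_l}Y\Pi_{\theta_l}|\qquad\text{for all }Y\in\mathcal S.
\end{equation}
\end{lemma}

\begin{proof}
By homogeneity we may assume $|\xi|=1$. By compactness it is then enough to find three vectors $n$ and a constant which work for all $\xi$ near a given $\xi_0=k_0+i\lambda_0e_3$.

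Choose a real unit vector $\theta_0$ orthogonal to $k_0$ and $e_3$, so that $\theta_0\cdot\xi_0=0$. There are infinitely many $n_0\in\mathcal N$ orthogonal to $\theta_0$, and we take one with $n_0\wedge\xi_0\neq0$. Then $n_0\wedge\xi_0$ is a nonzero multiple of $\theta_0$. For $(n,\xi)$ near $(n_0,\xi_0)$ we can therefore normalize $n\wedge\xi$ continuously to a vector $\vartheta(n,\xi)$ with $\vartheta\cdot\vartheta=1$ and $\vartheta(n_0,\xi_0)=\theta_0$. This vector is orthogonal to $n$ and $\xi$ and is nearly real, so it belongs to $\Theta_n(\xi)$.

If $n\cdot\theta_0\neq0$, then $\vartheta(n,\xi_0)$ is not parallel to $\theta_0$. Thus the complex line spanned by $\vartheta(n,\xi_0)$ is a continuous nonconstant function of $n$ in a connected neighborhood of $n_0$, and it takes infinitely many values. Choose $n_1,n_2,n_3\in\mathcal N$ in this neighborhood so that the vectors $\theta_l=\vartheta(n_l,\xi_0)$ are pairwise non-parallel.

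If $\Pi_{\theta_l}Y\Pi_{\theta_l}=0$ for $l=1,2,3$, the quadratic polynomial $Yv\cdot v$ vanishes on three distinct planes $\{\theta_l\cdot v=0\}$ of $\C^3$. It is then zero, and $Y=0$ by symmetry. This proves \eqref{three} at $\xi_0$. By continuity it holds for nearby $\xi$, with $\theta_l=\vartheta(n_l,\xi)$ and a larger constant.
\end{proof}

\noindent\textbf{Proof of Proposition \ref{support}:} By Lemmas \ref{gain} and \ref{algebra}, for $\xi=k+i\lambda e_3$ with $\lambda>0$,
\[
|\hat f(\xi)|\leq C\sum_{j=1}^J\big(\beta_{n_j}(k)+|\hat f(\xi)-\hat f_{n_j}(\xi)|\big).
\]
We take $L^2$ norms in $k$ and use \eqref{deep} to get
\[
\|e^{\lambda x_3}f\|\leq C\lambda^{-1}\|e^{\lambda x_3}f\|+Ce^{-c_0\epsilon^4\lambda}\|f\|,
\]
with $C$ independent of $\lambda$. For large $\lambda$ the first term on the right can be absorbed. Letting $\lambda\to\infty$ shows that $f=0$ in $\{x_3>-c_0\epsilon^4\}$.\hspace{\stretch{1}}$\Box$
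\medskip

We will use the proposition in the following form. Let $f\neq0$ have compact support, let $q\in\R^3$, and let $p$ be a point of $\supp f$ farthest from $q$. Then
\begin{equation}\label{farthest}
\text{$\mathcal If$ does not vanish near any line through $p$ orthogonal to $p-q$.}
\end{equation}

\section{Proof of Theorem 1.}

Let $K=\conv(\Gamma_0)$, a compact set. We show by induction on $m\geq0$ that
\[
f=\sigma_1^{(m)}-\sigma_2^{(m)}
\]
vanishes outside $K$. Assume this for all smaller indices. Then $\tau^m(\sigma_1-\sigma_2)\to f$ in $L^\infty(\Omega\setminus K)$.

Let $(A,B)$ be a test pair for a tube disjoint from $K$. By \eqref{transport}, the fields $u_A$ and $u_B$ of Proposition \ref{beam} solve the homogeneous equations in $\Omega$. Their magnetic traces are supported in $\Gamma$ for large $\tau$. Proposition \ref{orth} gives
\begin{equation}\label{limit}
\int_\Omega\tau^m(\sigma_1-\sigma_2)(e^{\tau\theta\cdot x}E_A)\cdot(e^{-\tau\theta\cdot x}E_B)\,dx=0.
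\end{equation}
By Proposition \ref{beam} the integral over $\Omega\cap K$ is $O(\tau^me^{-c\tau})$, and the integral over $\Omega\setminus K$ tends to $\int fA\cdot B\,dx$. This limit is therefore zero. For a fixed direction, the lines missing $K$ are covered by countably many tubes disjoint from $K$. So by \eqref{tubecrit}, $\mathcal If$ vanishes near every line which misses $K$.

Suppose that $\supp f$ contains a point outside $K$. Since $K$ is compact and convex, there is a closed ball containing $K$ but not this point. Let $q$ be its center and let $p$ be a point of $\supp f$ farthest from $q$. Every line through $p$ orthogonal to $p-q$ misses the ball, and hence misses $K$. This contradicts \eqref{farthest}. Thus $f=0$ outside $K$, and Theorem 1 follows.

\section{Proof of Theorem 2.}

The new point is that a solution can now be prescribed at only one end of its tube. We argue again by induction, with $f=\sigma_1^{(m)}-\sigma_2^{(m)}$ and $\tau^m(\sigma_1-\sigma_2)\to f$ in $L^\infty(\Omega)$.

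\begin{lemma}\label{oneend}
Let $\ell$ be an oriented line which meets $\Omega$, entering at a point of $\Gin$ and leaving at a point of $\Gout$. Then $\mathcal If=0$ on almost every line of some tube around $\ell$.
\end{lemma}

\begin{proof}
By convexity, the lines of a thin tube $D+\R\theta$ around $\ell$ meet $\Omega$ in segments $s_-(y)<s<s_+(y)$, where $s_\pm$ are continuous. We may assume that the disjoint compact sets $X_\pm=\{y+s_\pm(y)\theta:y\in D\}$ satisfy $X_-\subset\Gin$ and $X_+\subset\Gout$. The tube meets $\p\Omega$ only in these sets.

Let $(A,B)$ be a test pair. Take $\rho\in C^\infty(\R)$ with $\rho=0$ on $(-\infty,1]$ and $\rho=1$ on $[2,\infty)$. For large integers $N$ put $\rho_N=\rho(N(s_+(y)-s))$ on the tube. Then $\rho_NA$ is an amplitude which equals $A$ near $X_-$, and its support meets $\p\Omega$ only in $X_-$. In $\Omega$ we have $T(\rho_NA)=2(\p_\theta\rho_N)A$. With the operator $R_\tau$ of the conductivity $\sigma_1$, define
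\[
(E_1,H_1)=u_{\rho_NA}-R_\tau\big(2e^{-\tau\theta\cdot x}(\p_\theta\rho_N)A,\,0\big).
\]
This solves the homogeneous equations, and its magnetic trace is supported in $\Gin$ for large $\tau$. By \eqref{quasi}, any two large values of $N$ give the same trace once $\tau$ is large, and hence the same solution.

By Proposition \ref{beam} and \eqref{agmon1} with one fixed $N$, the family $e^{\tau\theta\cdot x}E_1$ is bounded in $L^2(\Omega)$. Let $V$ be an open neighborhood of $X_+$. For large $N$ we have $\rho_NA=A$ in $\Omega\setminus V$, and $\supp((\p_\theta\rho_N)A)+[0,\infty)\theta$ is disjoint from $\overline\Omega\setminus V$. So Proposition \ref{beam} and \eqref{agmon2} show that $e^{\tau\theta\cdot x}E_1\to A$ in $L^2(\Omega\setminus V)$. Since $V$ is arbitrary, the convergence also holds weakly in $L^2(\Omega)$.

In the same way we find a solution $(E_2,H_2)$ for $\sigma_2$, with magnetic trace supported in $\Gout$, such that $e^{-\tau\theta\cdot x}E_2\to B$ weakly in $L^2(\Omega)$ and strongly outside any neighborhood of $X_-$. As $X_+$ and $X_-$ are disjoint, $\Omega$ splits into two parts, on each of which one factor converges strongly and the other weakly. By Proposition \ref{orth}, \eqref{limit} holds with $E_1,E_2$ in place of $E_A,E_B$. Passing to the limit gives $\int fA\cdot B\,dx=0$, and we apply \eqref{tubecrit}.
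\end{proof}

The set of pairs $(x,n)$, with $n$ the exterior unit normal of a supporting plane at $x\in\p\Omega$, is compact. Hence there is an open ball $W$ around $x_0$, strictly separated from $\overline\Omega$ by a plane, such that $F(x_1)\subset\Gin$ and $B(x_1)\subset\Gout$ for all $x_1\in W$. An oriented line which passes through $W$ and later meets $\Omega$ enters in $\Gin$ and leaves in $\Gout$. On lines missing $\Omega$ we have $\mathcal If=0$ trivially. By Lemma \ref{oneend}, $\mathcal If$ vanishes near every line directed from a point of $W$ to a point of $\overline\Omega$.

Suppose that $f\neq0$. For unit vectors $n$ let
\[
d(n)=\max\{(x-x_0)\cdot n:x\in\supp f\}.
\]
This continuous function takes both signs, since $x_0$ is strictly separated from $\supp f$ by a plane. So $d(n_0)=0$ for some $n_0$. Let $q=x_0-tn_0$, let $p$ be a point of $\supp f$ farthest from $q$, and put $n=(p-q)/|p-q|$. The plane through $p$ orthogonal to $n$ supports $\supp f$, so its distance from $x_0$ is $|d(n)|$. As $t\to\infty$ we have $n\to n_0$, and thus for large $t$ this plane contains a point $x_1\in W$. The line from $x_1$ to $p$ contradicts \eqref{farthest}. Hence $f=0$, which proves Theorem 2.

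\section{Proof of Theorem 3.}

The argument of \cite{AU} moves the data from $\Gamma$ into $U$ by unique continuation. We replace this step by a statement which holds as $\tau\to\infty$ with an error smaller than any exponential in $\tau$. We call a quantity {\em negligible} if it is bounded by $Ce^{-c\tau^{3/2}}$ for large $\tau$.

\begin{lemma}\label{ucp}
Let $V\subset\R^3$ be open and connected, and let $\sigma(\tau)$ be bounded in $L^\infty(V)$. Suppose that $u=(E,H)$, depending on $\tau$, vanishes in a fixed nonempty open subset of $V$ and satisfies
\[
\|u\|_{L^2(V)}\leq1,\qquad L_\tau u=(0,G)\ \text{ in }V,
\]
where $\|G\|_{H^{-1}(V)}$ is negligible. Then $\|E\|_{L^2(K)}$ is negligible for every compact $K\subset V$. The constants depend only on the sets and on the constants in the assumptions.
\end{lemma}

\begin{proof}
The field $W=E+\tau^{-1}\sigma E=\tau^{-1}\curl H$ is divergence free, and $E=W+bW$ with $\|b\|_{L^\infty}\leq C/\tau$. Taking the curl of the second equation gives
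\begin{equation}\label{eqW}
\Delta W=\tau^2W+\curl\curl(bW)-\curl G.
\end{equation}

Let $B_\rho$ denote the ball of radius $\rho$ around a point $y$, and assume $\overline{B_{4\rho}}\subset V$. Let $\varphi=e^{-\kappa|x-y|}$ with $\kappa$ large. We use the classical Carleman estimate for the Laplacian in the following form. If $v,F_\alpha\in L^2$ are supported in $\{\rho/2\leq|x-y|\leq4\rho\}$ and $\Delta v=\sum_{|\alpha|\leq2}\p^\alpha F_\alpha$, then for large $\lambda$
\begin{equation}\label{carleman}
\lambda^{3/2}\|e^{\lambda\varphi}v\|\leq C\sum_{|\alpha|\leq2}\lambda^{|\alpha|}\|e^{\lambda\varphi}F_\alpha\|.
\end{equation}
Indeed, with $h=1/\lambda$ and $P=e^{\varphi/h}h^2\Delta e^{-\varphi/h}$, the usual estimate (see \cite{LL}) and ellipticity give $h^{1/2}\|w\|_{H^2_h}\leq C\|Pw\|$ in semiclassical Sobolev norms, for $w$ supported in a slightly larger shell. Apply this to a cutoff of $(1-h^2\Delta)^{-1}w$. The commutators are $O(h)$ and can be absorbed, as in \cite{KSU}. The result is $h^{1/2}\|w\|\leq C\|Pw\|_{H^{-2}_h}$, which implies \eqref{carleman}.

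We apply \eqref{carleman} to the components of $\chi W$, where $\chi$ is a cutoff supported in the shell and equal to one for $3\rho/4\leq|x-y|\leq3\rho$. By \eqref{eqW},
\[
\Delta(\chi W)=\tau^2\chi W+\curl\curl(b\chi W)+\sum_{|\alpha|\leq1}\p^\alpha(c_\alpha W)-\chi\curl G,
\]
where the matrices $c_\alpha$ are bounded and supported in $\supp\nabla\chi$. Take $\lambda=\delta\tau^{3/2}$ with $\delta>0$ fixed. The first two terms contribute at most $C(\tau^2+\lambda^2/\tau)\|e^{\lambda\varphi}\chi W\|$. This factor is $O(\tau^2)$, while $\lambda^{3/2}=\delta^{3/2}\tau^{9/4}$, so they can be absorbed. Since $\varphi$ decreases with $|x-y|$, we get for large $\tau$
\[
\|W\|_{L^2(B_{2\rho})}\leq Ce^{C\lambda}\big(\|W\|_{L^2(B_\rho)}+\|G\|_{H^{-1}(V)}\big)+Ce^{-c\lambda},
\]
with $C$ and $c$ independent of $\delta$. If $W$ is negligible in $B_\rho$, a small $\delta$ shows that it is negligible in $B_{2\rho}$. Finitely many such steps lead from the set where $u=0$ to a covering of $K$.
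\end{proof}

For $J\in L^2(\Omega)^3$ let $(E_j^J,H_j^J)=R_\tau(J,0)$, computed with the conductivity $\sigma_j$.

\begin{lemma}\label{interior}
Under the assumptions of Theorem 3, let $K\subset U$ be compact. For $J_1$ and $J_2$ supported in $K$,
\[
\Big|\int_\Omega(\sigma_1-\sigma_2)E_1^{J_1}\cdot E_2^{J_2}\,dx\Big|\leq Ce^{-c\tau^{3/2}}\|J_1\|\,\|J_2\|.
\]
\end{lemma}

\begin{proof}
Take a small open ball $B_0$ centered on $\Gamma$, with $B_0\cap\p\Omega\subset\Gamma$ and $B_0\cap\Omega\subset U$. The set $V=U\cup B_0$ is connected, and $V\setminus\overline\Omega$ is nonempty.

For $\Phi\in C_0^\infty(V)^3$ let $u_j^\Phi=(E_j^\Phi,H_j^\Phi)$ solve the homogeneous equations for $\sigma_j$ with magnetic trace $\nu\wedge\Phi$. By \eqref{agmon1}, $\|u_j^\Phi\|\leq C\tau\|\Phi\|_{H^1}$. By Lemma \ref{continuation}, both tangential traces of $u_1^\Phi-u_2^\Phi$ vanish on $\Gamma$. So its extension by zero solves $L_\tau u=0$ in $V$, and Lemma \ref{ucp} gives
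\begin{equation}\label{step1}
\|E_1^\Phi-E_2^\Phi\|_{L^2(K)}\leq Ce^{-c\tau^{3/2}}\|\Phi\|_{H^1}.
\end{equation}

Next let $J$ be supported in $K$, and extend $u=(E_1^J-E_2^J,H_1^J-H_2^J)$ by zero. Then $\|u\|\leq C\|J\|$. Since the magnetic trace vanishes, $L_\tau u=(0,G)$ in $V$, where $G$ is the distribution $\Phi\mapsto-\langle E_1^J-E_2^J,\Phi\rangle$. By \eqref{green},
\[
\langle E_j^J,\Phi\rangle=-\int_\Omega E_j^\Phi\cdot J\,dx.
\]
Thus \eqref{step1} gives $\|G\|_{H^{-1}(V)}\leq Ce^{-c\tau^{3/2}}\|J\|$, and a second use of Lemma \ref{ucp} yields
\[
\|E_1^J-E_2^J\|_{L^2(K)}\leq Ce^{-c\tau^{3/2}}\|J\|.
\]
Finally, two applications of \eqref{green} show that the integral in the statement equals $\int(E_2^{J_1}-E_1^{J_1})\cdot J_2\,dx$.
\end{proof}

We can now finish the proof. If $\sigma_1\neq\sigma_2$, let $m$ be the first index for which $f=\sigma_1^{(m)}-\sigma_2^{(m)}\neq0$. Then $\supp f\subset\Omega\setminus U$, and $\tau^m(\sigma_1-\sigma_2)\to f$ in $L^\infty$. Fix $q\in\R^3$, a point $p\in\supp f$ farthest from $q$, and an oriented line $\ell_0$ through $p$ orthogonal to $p-q$. This line meets $\supp f$ only at $p$, and the component of $\ell_0\cap\Omega$ containing $p$ lies in $U$ near both of its ends.

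It follows that for every line close to $\ell_0$, of direction $\theta$, and every sufficiently thin tube around it, there is a cutoff $\rho=\rho(\theta\cdot x)$ with three properties. The part of the tube in $\supp\rho$ is a compact subset of $\Omega$, the part in $\supp\p_\theta\rho$ is a compact subset of $U$, and $\rho=1$ where the tube meets $\supp f$.

Let $(A,B)$ be a test pair for such a tube. For large $\tau$ the fields $u_{\rho A}$ and $u_{\rho B}$ have zero magnetic trace. Hence $E_{\rho A}=E_1^{J_1}$ and $E_{\rho B}=E_2^{J_2}$, where
\[
J_1=2e^{-\tau\theta\cdot x}(\p_\theta\rho)A,\qquad J_2=-2e^{\tau\theta\cdot x}(\p_\theta\rho)B.
\]
These sources are supported in a fixed compact subset of $U$, and their norms are $O(e^{C\tau})$. Proposition \ref{beam} and Lemma \ref{interior} give
\[
\int fA\cdot B\,dx=\lim_{\tau\to\infty}\tau^m\int_\Omega(\sigma_1-\sigma_2)E_{\rho A}\cdot E_{\rho B}\,dx=0.
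\]
By \eqref{tubecrit}, $\mathcal If$ vanishes near $\ell_0$. This contradicts \eqref{farthest} and proves Theorem 3.

\end{document}
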